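\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\Par}{\mathsf P}
\newcommand{\Is}{\mathrm{Is}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\sH}{\mathscr H}
\newcommand{\tH}{\widetilde H}
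\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Tight Low Degree Hardness for Optimizing Mean Field Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the largest energy that stable algorithms and low degree polynomials can reach in a spherical or Ising mixed $p$-spin glass. Huang and Sellke showed that in even models, algorithms with concentrated overlaps cannot exceed the value $\ALG$ of the Parisi formula extended to non-monotone order parameters. For low degree polynomials, this threshold was known only in pure spherical models and at constant degree.

We prove, for every mixture and external field, that any algorithm exceeding $\ALG$ is chaotic: the probability that it succeeds and gives nearby outputs on two $\rho$-correlated Hamiltonians is at most $Ce^{-c(1-\rho)N}$. Consequently, normalized polynomials of degree $D$ exceed $\ALG$ with probability $O(D/N)$. The resulting range $D=o(N)$ is optimal. We also extend the theorem of Huang and Sellke to odd interactions, and we show that message passing attains $\ALG$ in the Ising model even if the extended Parisi formula has no minimizer. The hardness proof rests on a TAP functional that is locally concave up to bounded rank, and on a Stein identity obeyed by those critical points which can be followed as the disorder varies.
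\end{abstract}

\tableofcontents

\section{Introduction}

Mean field spin glasses are among the few non-convex random optimization problems in which the limit of efficient computation has an exact conjectured value. The evidence that this value cannot be exceeded is of two kinds. There are lower bounds at the exact threshold against algorithms whose outputs concentrate. There are also lower bounds against low degree polynomials, a standard proxy for efficient algorithms, but these generally stop short of the threshold. This paper proves hardness at the exact threshold for both classes, in all spherical and Ising mixed $p$-spin models.

Fix $h\ge0$ and a nonzero mixture $\xi(t)=\sum_{p\ge2}\gamma_p^2t^p$ with $\xi(2)<\infty$. Odd $p$ are allowed. For independent standard Gaussians $g_{i_1\dots i_p}$, let
\[
H(\sigma)=h\sum_{i=1}^N\sigma_i+\tH(\sigma),\qquad
\tH(\sigma)=\sum_{p\ge2}\frac{\gamma_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^Ng_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p}.
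\]
Thus $\E\tH(x)\tH(y)=N\xi(\la x,y\ra/N)$. We identify $H$ with its coefficients and write $\sH_N$ for the space of Hamiltonians. The spherical model maximizes $H$ over the sphere of radius $\sqrt N$, and the Ising model over $\{-1,1\}^N$. The limit of $\max H/N$ is denoted $\OPT$. Algorithms may output any point of the convex hull $\cD_N$, which is respectively
\[
B_N=\{x:\|x\|_2^2\le N\}\qquad\text{or}\qquad C_N=[-1,1]^N .
\]

\subsection{$\ALG$ and the Parisi Functional}

Let $\mathscr S$ be the set of right-continuous step functions $\zeta:[0,1)\to[0,\infty)$ with finitely many steps. They need not be monotone. The Parisi PDE is
\begin{equation}\label{eq:pde}
\partial_t\Phi+\tfrac12\xi''(t)\big(\partial_{xx}\Phi+\zeta(t)(\partial_x\Phi)^2\big)=0,\qquad (t,x)\in[0,1)\times\R .
\end{equation}
It is solved by the Cole--Hopf formula. If $\zeta=z$ on $[t,t')$ and $Z\sim\mathcal N(0,1)$, then
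\begin{equation}\label{eq:colehopf}
\Phi(t,x)=z^{-1}\log\E\exp\big(z\,\Phi(t',x+\sqrt{\xi'(t')-\xi'(t)}\,Z)\big),
\end{equation}
read as a plain expectation when $z=0$. Let $\Phi_\zeta$ be the solution with $\Phi_\zeta(1,x)=|x|$. For $B>\int_0^1\xi''\zeta$, let $B_\zeta(t)=B-\int_t^1\xi''\zeta$. Set
\[
\Par^\Is(\zeta)=\Phi_\zeta(0,h)-\frac12\int_0^1t\xi''(t)\zeta(t)\,dt,\qquad
\Par^\Sp(B,\zeta)=\frac{h^2}{2B_\zeta(0)}+\frac12\int_0^1\Big(\frac{\xi''}{B_\zeta}+B_\zeta\Big)dt,
\]
and let $\ALG^\Is$ and $\ALG^\Sp$ be their infima over all admissible arguments. We write $\ALG$ for the one belonging to the model at hand. Both functionals are continuous in $\zeta\in L^1(\xi''dt)$ (see \cite[Proposition 6.1]{AMS21} for $\Par^\Is$), so these are the thresholds defined in \cite{AMS21,HS25a} with a larger class of $\zeta$. Restricting to nondecreasing $\zeta$ gives $\OPT$ instead; see \cite{AC17} for the Ising case.

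The algorithms of \cite{Sub21,Mon19,AMS21,Sel24} reach $\ALG-\eps$, assuming in the Ising case that the infimum over the larger class is attained. Huang and Sellke \cite{HS25a} proved that for even $\xi$, no algorithm with concentrated overlaps reaches $\ALG+\eps$. This covers Lipschitz algorithms. It does not cover low degree polynomials, whose overlaps need not concentrate. One consequence of our results is that polynomials have the same threshold.

\begin{theorem}\label{thm:intro}
Consider either model, let $\pi$ be the nearest point projection onto $\cD_N$, and let $\eps>0$.
\begin{enumerate}
\item[(a)] There is $C=C(\xi,h,\eps)$ such that every polynomial $f:\sH_N\to\R^N$ of degree at most $D$ with $\E\|f(H)\|_2^2\le LN$ satisfies
\[
\P\big[H(\pi(f(H)))/N\ge\ALG+\eps\big]\le C(1+LD)/N .
\]
\item[(b)] If $D_N\to\infty$, there are polynomials $f_N$ of degree at most $D_N$ with $\E\|f_N(H)\|_2^2\le N$ and
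\[
\P\big[H(\pi(f_N(H)))/N\ge\ALG-\eps\big]\to1 .
\]
\end{enumerate}
\end{theorem}

So the threshold is exactly $\ALG$ throughout the range $1\ll D\ll N$. When $\ALG<\OPT$ this range cannot be extended upward, because polynomials of degree $O_\eps(N)$ reach $\OPT-\eps$ \cite{HS25b}.

\subsection{Critical Points of a TAP Functional as a Barrier to Algorithms}

The branching overlap gap property (OGP) of \cite{HS25a} requires control of all pairwise overlaps in a large tree of outputs. Stability only says that nearby inputs have nearby outputs. We therefore use a different obstruction, built in three steps.

First, to a near-minimizer $\zeta$ we attach a Thouless--Anderson--Palmer (TAP) functional $F_H$ on the interior of $B_N$. It dominates $H$ up to a small error. Although $\zeta$ is not monotone, $F_H$ is strongly concave near \emph{every} point, apart from boundedly many directions. Gradient ascent turns an output above $\ALG$ into a high approximate critical point of $F_H$, and the concavity leaves such a point only boundedly many ways to move.

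Second, we run the algorithm along a Markov chain of $n$ Hamiltonians. If its output never jumps, the last critical point is close to one of $C^n$ candidates determined at the start of the chain. When $n\ll N$, the noise injected along the chain looks typical at every candidate.

Third, we reverse time and compute the linear response of the last critical point to the noise. Typicality of the noise then becomes a Stein identity, which says that the local fields at this point are Gaussian and determines its energy. It\^o's formula now bounds $F_H/N$ at this point by the Parisi functional. Hence a critical point that can be followed cannot be high.

\subsection{Related Work}

The OGP was introduced by Gamarnik and Sudan \cite{GS14} and applied to low degree polynomials for spin glasses in \cite{GJW20}. Huang and Sellke \cite{HS25b} extended this to degree $o(N)$ and success probability $o(1)$, at energies near $\OPT$. They asked whether such hardness could be obtained at the threshold given by the branching OGP. Theorem~\ref{thm:intro} gives that conclusion for spin glasses. We use two ideas from their paper: positive correlation along a reversible chain of Hamiltonians, and obstructions that hold conditionally on one of the Hamiltonians.

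The closest earlier result is due to Sellke \cite{Sel25}, who proved hardness at $\ALG$ for constant degree polynomials in pure spherical models. There, all critical points of $H$ above $\ALG$ are wells. He reaches a well by gradient ascent, follows it by enumerating its few soft directions, and so reduces to Lipschitz hardness. Our use of gradient ascent and enumeration comes from his work. The new ingredients are the passage from $H$ to $F_H$, which supplies wells in every model, and the Stein identity, which replaces the reduction and tolerates $o(N)$ steps. For Lipschitz algorithms, the evenness assumption of \cite{HS25a} was removed for spherical models in \cite{HS23}, and exact thresholds for perceptrons were found in \cite{HSS26}.

Our $F_H$ has the form of the generalized TAP free energy of Subag \cite{Sub24} and Chen, Panchenko and Subag \cite{CPS23}, with the order parameter frozen. A functional of this kind guides the Hessian ascent algorithm of \cite{JSS25}. The sign of the bulk TAP Hessian goes back to Plefka \cite{Ple82}, Gaussian comparison was applied to TAP Hessians in \cite{CFM23}, and Hessians were controlled uniformly over the ball in \cite{Sub21}. Stability under couplings was used as an obstruction to sampling in \cite{AMS22}. Our algorithm uses the martingale dual of the Parisi formula, developed in \cite{AMS21} and by Mourrat \cite{Mou23,Mou25}. Its time steps follow a recursion like Bolthausen's \cite{Bol14}.

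\section{The Optimal Energy of Stable Algorithms}

\subsection{Algorithms and Couplings}

We write $\la x,y\ra_N=\la x,y\ra/N$ and $\|x\|_N^2=\la x,x\ra_N$. The letter $G$ denotes a copy of $\tH$. Hamiltonians $H,H'$ are \emph{$\rho$-correlated} if $\tH'=\rho\tH+\sqrt{1-\rho^2}\,G$ with $G$ independent of $H$.

\begin{definition}
An \emph{algorithm} is a Markov kernel $H\mapsto\mu_H$ from $\sH_N$ to $\cD_N$, or to another set when specified. A \emph{$\rho$-coupling} of it is a random tuple $(H,\sigma,H',\sigma')$ in which $H,H'$ are $\rho$-correlated and, conditionally on $(H,H')$, the points $\sigma$ and $\sigma'$ have laws $\mu_H$ and $\mu_{H'}$.
\end{definition}

For example, one may run a randomized algorithm on $H$ and $H'$ with the same seed. For square integrable $f:\sH_N\to\R^N$, let $f^{=j}$ be the degree $j$ part of its Hermite expansion. Define
\[
\mathsf W_j(f)=\E\|f^{=j}(H)\|_N^2,\qquad I(f)=\sum_jj\,\mathsf W_j(f).
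\]
For $\rho$-correlated $H,H'$ we have $\E\la f(H),f(H')\ra_N=\sum_j\rho^j\mathsf W_j(f)$, and so
\begin{equation}\label{eq:hermite}
\E\|f(H)-f(H')\|_N^2=2\sum_j(1-\rho^j)\mathsf W_j(f)\le2(1-\rho)I(f).
\end{equation}

\subsection{Main Results}

The next three theorems hold in both the spherical and Ising models. All constants in them depend only on $\xi,h,\eps$.

\begin{theorem}[Main Result]\label{thm:main}
For every $\eps>0$ there are $\eta,c,C>0$ such that for all $N$, all $\rho\in[0,1]$, and every $\rho$-coupling of every algorithm,
\[
\P\big[H(\sigma)/N\ge\ALG+\eps\ \text{ and }\ \|\sigma-\sigma'\|_N\le\eta\big]\le Ce^{-c(1-\rho)N}.
\]
\end{theorem}

\begin{theorem}\label{thm:degree}
For every $\eps>0$ there is $C$ such that for every square integrable $f:\sH_N\to\R^N$ and every $1$-Lipschitz $\pi:\R^N\to\cD_N$,
\[
\P\big[H(\pi(f(H)))/N\ge\ALG+\eps\big]\le C(1+I(f))/N .
\]
\end{theorem}

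This contains Theorem~\ref{thm:intro}(a), where $I(f)\le LD$. Following \cite{HS25a}, call $\cA:\sH_N\to\cD_N$ \emph{$(\iota,\nu)$ overlap concentrated} if for every $\rho\in[0,1]$ and $\rho$-correlated $H,H'$, the overlap $\la\cA(H),\cA(H')\ra_N$ is within $\iota$ of its mean with probability at least $1-\nu$. We recover the main theorem of \cite{HS25a} without its evenness assumption.

\begin{theorem}\label{thm:oc}
For every $\eps>0$ there are $\iota,c,N_0>0$ such that for $N\ge N_0$, every $(\iota,\nu)$ overlap concentrated $\cA$ satisfies
\[
\P\big[H(\cA(H))/N\ge\ALG+\eps\big]\le e^{-cN}+3\nu^c .
\]
\end{theorem}

In the other direction, we remove the assumption in \cite{AMS21,Sel24} that a minimizer exists.

\begin{theorem}\label{thm:alg}
For every $(\xi,h)$ and $\eps>0$ there is an approximate message passing (AMP) algorithm $\cA$ with values in $C_N$, using Lipschitz nonlinearities and a number of iterations independent of $N$, such that $\P[H(\cA(H))/N\ge\ALG^\Is-\eps]\to1$.
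\end{theorem}

Theorem~\ref{thm:main} also handles discontinuous rounding.

\begin{corollary}\label{cor:stable}
Fix $\eps>0$. A sequence of algorithms reaches energy $\ALG+\eps$ with probability $o(1)$ in each of the following cases.
\begin{enumerate}
\item[(a)] For each fixed $k$, it has $(1-k/N)$-couplings with $\|\sigma-\sigma'\|_N\to0$ in probability.
\item[(b)] It outputs $\sigma_i=\mathrm{sign}(f_i(H)-U_i)$, where $f$ has degree $o(N)$, $\E\|f\|_N^2=O(1)$, and the $U_i$ are independent and uniform on $[-1,1]$.
\item[(c)] It outputs $\sigma_i=\mathrm{sign}(f_i(H))$, where $f$ has degree $o(\sqrt N)$. No normalization is required.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (a), Theorem~\ref{thm:main} bounds the success probability by $Ce^{-ck}+o(1)$ for every $k$. The other cases reduce to (a). In (b), sharing the $U_i$ gives $\E\|\sigma-\sigma'\|_N^2\le2\E\|f(H)-f(H')\|_N$, and we apply \eqref{eq:hermite}. In (c), the sign of a degree $D$ polynomial differs on $\rho$-correlated Gaussian inputs with probability $O(D\sqrt{1-\rho})$, by a theorem of Kane \cite{Kan11}.
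\end{proof}

\begin{remark}
The exponent in Theorem~\ref{thm:main} has the optimal order when $\ALG+\eps<\OPT$. Let $\mu_H\propto e^{\beta H}$ on $\{-1,1\}^N$, or on a fine net of the sphere with $e^{O(N)}$ points. For a large constant $\beta$, a sample exceeds $\ALG+\eps$ with probability $1-e^{-\Omega(N)}$. Also
\[
\E\,\mathrm{KL}(\mu_H\|\mu_{H'})=\beta(1-\rho)\,\E\int\tH\,d\mu_H\le C(1-\rho)N .
\]
Since $1-\mathrm{TV}\ge\frac12e^{-\mathrm{KL}}$, the maximal coupling has $\P[\sigma=\sigma']\ge\frac12e^{-C(1-\rho)N}$. This dominates the failure probability once $1-\rho$ is below a small constant.
\end{remark}

\begin{remark}
We do not know whether Corollary~\ref{cor:stable}(c) holds up to degree $o(N)$, and we do not claim that the probability bound in Theorem~\ref{thm:intro}(a) is optimal. As with all results of this type, nothing here is a lower bound against every polynomial time algorithm.
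\end{remark}

\subsection{Notation and Preliminaries}

Scalar functions act on vectors coordinatewise, and $\bar x=N^{-1}\sum_ix_i$. Distances in $\R^N$ and vector-valued $O(\cdot)$ terms are measured in $\|\cdot\|_N$. The constants $c,C>0$ may change from line to line and never depend on $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability at most $Ce^{-cN}$. All probability bounds of this form hold for small $N$ after enlarging $C$, so we may assume that $N$ is large.

We use the following standard estimate; see \cite[Corollary 59]{BSZ20} or \cite[Proposition 2.3]{HS25a}, whose proof does not use evenness.

\begin{proposition}\label{prop:regular}
There is $C_*=C_*(\xi)$ such that w.o.p., $|\la\nabla^kG(x),v^1\otimes\dots\otimes v^k\ra|\le C_*N$ for all $0\le k\le3$ and all $x,v^1,\dots,v^k\in B_N$.
\end{proposition}

We call such a $G$ \emph{regular}, and call $H$ regular if $\tH$ is. For $\rho<1$, a $\rho$-correlated pair is regular if $H$, $H'$ and $(\tH-\tH')/\sqrt{2(1-\rho)}$ are all regular. This holds w.o.p., and then
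\begin{equation}\label{eq:pair}
\sup_{x\in B_N}\Big(|H(x)-H'(x)|/N+\|\nabla H(x)-\nabla H'(x)\|_N\Big)\le C\sqrt{1-\rho}.
\end{equation}

\paragraph{Organization.}
Section~\ref{sec:main} defines the TAP functional, states two propositions about it, and deduces Theorems~\ref{thm:main}--\ref{thm:oc}. The propositions are proved in Sections~\ref{sec:concave} and \ref{sec:response}. Section~\ref{sec:alg} proves Theorem~\ref{thm:alg} and Theorem~\ref{thm:intro}(b). Appendix~\ref{app} contains the estimates on the Parisi PDE.

\section{Proof of the Impossibility Results}\label{sec:main}

In Sections~\ref{sec:main}--\ref{sec:response} we fix $\eps\in(0,1)$ and prove the theorems with $8\eps$ in place of $\eps$. Constants may depend on $\xi,h,\eps$.

\subsection{The TAP Functional}

For $\zeta\in\mathscr S$ and $B>\int_0^1\xi''\zeta$, let $\Phi$ solve \eqref{eq:pde} with terminal condition
\[
\Phi(1,x)=\frac{x^2}{2B}+\frac B2\quad\text{(spherical)},\qquad
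\Phi(1,x)=\frac{x^2}{2B}+\sqrt{x^2+B^{-2}}\quad\text{(Ising)},
\]
and put $\Par=\Phi(0,h)-\frac12\int_0^1t\xi''\zeta\,dt$. In the spherical case
\begin{equation}\label{eq:sphPhi}
\Phi(t,x)=\frac{x^2}{2B_\zeta(t)}+\frac B2+\frac12\int_t^1\frac{\xi''}{B_\zeta},
\end{equation}
and integration by parts gives $\Par=\Par^\Sp(B,\zeta)$. In the Ising case $\Par\downarrow\Par^\Is(\zeta)$ as $B\to\infty$, by \eqref{eq:colehopf} and dominated convergence. In either case we fix $\zeta$ and $B$ with $\Par\le\ALG+\eps$. Define
\[
\Lambda(t,y)=\min_{x\in\R}\{\Phi(t,x)-xy\},\qquad A(t,y)=\partial_{xx}\Phi(t,X(t,y)),
\]
where $X(t,y)$ is the minimizer. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:smooth}
There are constants $0<a_-<a_+$ such that on $[0,1]\times\R$,
\[
X(t,0)=0,\qquad\partial_yX=1/A,\qquad a_-\le A\le a_+,\qquad|\partial_yA|+|\partial_y^2A|\le C .
\]
The functions $X$, $A$ and $\partial_yA$ are $C(1+|y|)$-Lipschitz in $t$. Moreover $\partial_y\Lambda=-X$, and $\partial_t\Lambda=-\frac12\xi''(A+\zeta y^2)$ away from the jumps of $\zeta$.
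\end{lemma}

For $m\in B_N$, write $q=q(m)=\|m\|_N^2$ and set
\[
U(m)=\overline{\Lambda(q,m)}-\frac12\int_q^1t\xi''(t)\zeta(t)\,dt .
\]
Then $U\le C$, because $\Lambda(q,y)\le\Phi(q,0)$. Also $U\ge0$ on $\cD_N$. Indeed, in the spherical case \eqref{eq:sphPhi} gives $U=\frac12\int_q^1(B_\zeta+\xi''/B_\zeta)$. In the Ising case, comparison with the terminal conditions $\pm x$ in \eqref{eq:colehopf} gives $\Phi(q,x)\ge|x|+\frac12\int_q^1\xi''\zeta$. Hence $\Lambda(q,y)\ge\frac12\int_q^1\xi''\zeta$ for $|y|\le1$.

Choose $\kappa\in(0,1)$ so that $|H(\kappa\sigma)-H(\sigma)|\le\eps N$ for all regular $H$ and $\sigma\in B_N$. Then choose $\lambda>0$ with $\lambda\log(1-\kappa^2)\ge-\eps$. The \emph{TAP functional} is
\[
F_H(m)=H(m)+NU(m)+N\lambda\log(1-q(m)),\qquad q(m)<1 .
\]
For regular $H$ and $\sigma\in\cD_N$, our choices give
\begin{equation}\label{eq:dominate}
F_H(\kappa\sigma)/N-\Par\ \ge\ H(\sigma)/N-\ALG-3\eps .
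\end{equation}
Because of the logarithm, there is $r_1\in(0,1)$ such that for regular $H$,
\begin{equation}\label{eq:inside}
F_H(m)\ge N\Par\quad\Longrightarrow\quad\|m\|_N\le r_1 .
\end{equation}
Let $B_N'=\{m:\|m\|_N\le(1+r_1)/2\}$. When we differentiate $F_H$, the terms containing $\zeta(q)$ cancel, leaving
\begin{equation}\label{eq:grad}
\nabla F_H(m)=\nabla H(m)-X(q,m)-\ell(m)\,m,
\end{equation}
where
\[
a(m)=A(q,m)\in\R^N,\qquad\ell(m)=\xi''(q)\,\overline{a(m)}+\frac{2\lambda}{1-q}.
\]
The right side of \eqref{eq:grad} is continuous, so the formula also holds when $q$ is a jump of $\zeta$. By Lemma~\ref{lem:smooth}, the maps $a$, $\ell$ and, for regular $H$, $\nabla F_H$ are bounded by $C$ and $C$-Lipschitz on $B_N'$. Define
\[
\Crit_\alpha(H)=\{m\in B_N':\|\nabla F_H(m)\|_N\le\alpha\}.
\]
We call $m$ \emph{high} for $H$ if $F_H(m)\ge N(\Par+\eps)$.

\subsection{Two Properties of the Landscape}

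The first property is local concavity up to bounded rank.

\begin{proposition}\label{prop:concave}
There are constants $r,K>0$ such that w.o.p. $H$ is regular and the following holds. For each $z\in B_N'$ there is an orthogonal projection $\Pi$ of rank at most $K$ such that all $m,m'\in B_N'$ within distance $r$ of $z$ satisfy
\[
\la\nabla F_H(m')-\nabla F_H(m),m'-m\ra_N\le-\tfrac\lambda2\|m'-m\|_N^2+K\|\Pi(m'-m)\|_N^2 .
\]
\end{proposition}

We call such an $H$ \emph{good}. The second property concerns a statistic that detects whether a point is correlated with a Hamiltonian. Let $\mathcal T$ be the set of $C^2$ functions $\phi:\R\to\R$ with $|\phi(0)|,\|\phi'\|_\infty,\|\phi''\|_\infty\le1$, and define
\[
\Delta(G,x)=\max\Big\{|G(x)|/N,\ \sup_{\phi\in\mathcal T}|\la\phi(x),\nabla G(x)\ra_N|\Big\}.
\]

\begin{proposition}\label{prop:response}
There are constants $\delta_0,C_0>0$ such that the following holds for every sufficiently small $s_0>0$ and every $s\in[s_0/2,s_0]$. Let $m$ be a random point, arbitrarily coupled with $H$. Let $G$ be independent of $(H,m)$, and set
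\[
\tH^\circ=\sqrt{1-s^2}\,\tH+sG,\qquad G^\circ=s\tH-\sqrt{1-s^2}\,G .
\]
Then w.o.p., with constants depending on $s_0$, this implication holds: if $m\in\Crit_{s^2}(H)$ is high, there is $m^\circ\in\Crit_{C_0s^2}(H^\circ)$ with
\[
\|m^\circ-m\|_N\le C_0s\qquad\text{and}\qquad\Delta(G^\circ,m^\circ)\ge\delta_0s/2 .
\]
\end{proposition}

Note that $G^\circ$ is independent of $H^\circ$. The next two lemmas show that $H^\circ$ has few critical points near a given point, and that $\Delta$ is small at any point chosen independently of $G^\circ$.

\begin{lemma}\label{lem:cover}
Let $H$ be good, $z\in B_N'$ and $\alpha\in(0,1)$. The points of $\Crit_\alpha(H)$ within distance $r$ of $z$ can be covered by at most $(3/\alpha)^K$ balls of radius $C\alpha$ centered in $B_N'$.
\end{lemma}

\begin{proof}
Take a maximal set of such points whose images under $\Pi$ are $\alpha$-separated. By a volume bound it has at most $(3/\alpha)^K$ elements. Any other such point differs from one of these by a vector $v$ with $\|\Pi v\|_N\le\alpha$. Proposition~\ref{prop:concave} gives $\frac\lambda2\|v\|_N^2\le2\alpha\|v\|_N+K\alpha^2$, so $\|v\|_N\le C\alpha$.
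\end{proof}

\begin{lemma}\label{lem:null}
For regular $G$, the map $\Delta(G,\cdot)$ is $C$-Lipschitz on $B_N$. For each fixed $t>0$ and $x\in B_N$, w.o.p. $\Delta(G,x)<t$, with constants that depend on $t$ but not on $x$.
\end{lemma}

\begin{proof}
The first claim holds because each $\phi\in\mathcal T$ is $1$-Lipschitz and $\|\phi(x)\|_N\le2$. For the second, let $q=q(x)$. Then $G(x)\sim\mathcal N(0,N\xi(q))$, and $\nabla G(x)$ has the law of $\sqrt{\xi'(q)}\,z+\sqrt{\xi''(q)/N}\,z_0x$ for a standard Gaussian $(z_0,z)\in\R^{1+N}$. The supremum in $\Delta$ is $CN^{-1/2}$-Lipschitz in $(z_0,z)$. By Gaussian concentration it suffices to show that $\E\sup_\phi|\la\phi(x),z\ra_N|\to0$. Write
\[
\la\phi(x),z\ra_N=\phi(0)\bar z+\int_0^\infty\Big(\phi'(y)\la1_{x>y},z\ra_N-\phi'(-y)\la1_{x<-y},z\ra_N\Big)dy .
\]
At most $N/y^2$ coordinates have $|x_i|>y$. So each inner product in the integral has expected absolute value at most $N^{-1/2}\min(1,1/y)$, and vanishes for $y\ge\sqrt N$. The expected supremum is therefore $O(N^{-1/2}\log N)$.
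\end{proof}

\subsection{High Critical Points Cannot Be Followed}

The weight $w$ in the next proposition is needed only for Theorem~\ref{thm:degree}.

\begin{proposition}\label{prop:chain}
There are constants $\alpha>0$ and $\rho_0<1$ with the following property. Let $\rho\in[\rho_0,1]$, and let $(H,m,H',m')$ be a $\rho$-coupling of a $B_N'$-valued algorithm. Let $\mathcal E$ be the event that $m\in\Crit_\alpha(H)$ and $m'\in\Crit_\alpha(H')$ are both high and $\|m-m'\|_N\le r/2$. Then for every measurable $w:\sH_N\to[0,1]$,
\begin{equation}\label{eq:weighted}
\E[w(H)w(H')1_{\mathcal E}]\le Ce^{-c(1-\rho)N}\,\E[w(H)^2]+Ce^{-cN}.
\end{equation}
\end{proposition}

\begin{proof}
The case $\rho=1$ is trivial. Let $s_0$ be a small constant. Take $\alpha=s_0^2/4$, and take $\rho_0$ with $1-\rho_0^4\le s_0^2/2$. Let $n$ be the least even integer for which $s^2:=1-\rho^{2n}\ge s_0^2/2$. Then $s\in[s_0/2,s_0]$. Since $\rho^{2n}\ge1/2$, we also have $n\le1/(1-\rho)$.

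Swapping $(H,m)$ and $(H',m')$ with probability $1/2$ produces another $\rho$-coupling and leaves the left side of \eqref{eq:weighted} unchanged. So we may assume that the two pairs are exchangeable. Let $(H^j,m^j)_{0\le j\le n}$ be the stationary reversible Markov chain whose consecutive states have this joint law. Let $\mathcal E_n$ be the event that $\mathcal E$ holds at all $n$ steps. We claim that
\begin{equation}\label{eq:chain}
\P[\mathcal E_n]\le C^ne^{-cN}.
\end{equation}

In a $\rho$-coupling, $m$ and $H'$ are conditionally independent given $H$. Thus each step of the chain adds Gaussian noise that is independent of the past, and the same is true in reversed time. It follows that
\[
\tH^n=\sqrt{1-s^2}\,\tH^0+sG^\circ,\qquad\tH^0=\sqrt{1-s^2}\,\tH^n+sG,
\]
where $G^\circ$ is independent of $(H^0,m^0)$ and $G$ is independent of $(H^n,m^n)$. Eliminating $\tH^0$ gives $G^\circ=s\tH^n-\sqrt{1-s^2}\,G$. We are therefore in the setting of Proposition~\ref{prop:response} for the pair $(H^n,m^n)$, with $H^\circ=H^0$.

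Outside an event of probability $Cne^{-cN}$, the Hamiltonian $H^0$ is good, $G^\circ$ and all pairs $(H^0,H^j)$ are regular, and the implication in Proposition~\ref{prop:response} holds. Suppose that $\mathcal E_n$ holds as well. By \eqref{eq:pair}, every $m^j$ lies in $\Crit_{C_1s}(H^0)$, for a constant $C_1$ independent of $s_0$. We also obtain $m^\circ\in\Crit_{C_0s^2}(H^0)$ within $C_0s$ of $m^n$, with $\Delta(G^\circ,m^\circ)\ge\delta_0s/2$.

We now define finite sets depending only on $(H^0,m^0)$. Let $L_0=\{m^0\}$. Let $L_j$ consist of the centers given by Lemma~\ref{lem:cover} for $H^0$ and all $z\in L_{j-1}$, using the tolerance $C_1s$ for $1\le j\le n$ and the tolerance $C_0s^2$ for $j=n+1$. Then $|L_{n+1}|\le(Cs_0^{-2})^{K(n+1)}$.

If $m^{j-1}$ is within $r/2$ of $L_{j-1}$, then $m^j$ is within $r$ of $L_{j-1}$, and hence within $CC_1s$ of $L_j$. For small $s_0$ this is at most $r/2$, so the induction continues up to $j=n$. In the same way, $m^\circ$ is within $CC_0s^2$ of some $x\in L_{n+1}$. By the Lipschitz bound in Lemma~\ref{lem:null}, for small $s_0$,
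\[
\Delta(G^\circ,x)\ge\delta_0s/2-O(s^2)\ge\delta_0s_0/8 .
\]
Fix such an $s_0$. Since $G^\circ$ is independent of $L_{n+1}$, Lemma~\ref{lem:null} and a union bound prove \eqref{eq:chain}.

Finally, define a self-adjoint contraction $T$ on $L^2(\mathrm{Law}(H,m))$ by
\[
\la f,Tg\ra=\E[f(H,m)g(H',m')1_{\mathcal E}].
\]
The Markov property gives $\la w,T^nw\ra\le\P[\mathcal E_n]$. As $n$ is even, Jensen's inequality for the spectral measure of $w$ gives
\[
\Big(\frac{\la w,Tw\ra}{\|w\|^2}\Big)^n\le\frac{\la w,T^nw\ra}{\|w\|^2}\le\frac{C^ne^{-cN}}{\|w\|^2}.
\]
If $\|w\|^2\ge e^{-cN/2}$, take $n$-th roots and use $1/n\ge1-\rho$. Otherwise $\la w,Tw\ra\le\|w\|^2\le e^{-cN/2}$.
\end{proof}

Gradient ascent removes the requirement that the outputs be critical.

\begin{proposition}\label{prop:tap}
There are constants $\eta>0$ and $\rho_1<1$ with the following property. For $\rho\in[\rho_1,1]$ and any $\rho$-coupling $(H,x,H',x')$ of an algorithm with values in the interior of $B_N$, the bound \eqref{eq:weighted} holds for the event
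\[
\mathcal E'=\{F_H(x)\ge N(\Par+2\eps),\ \|x-x'\|_N\le\eta\}.
\]
\end{proposition}

\begin{proof}
Assume $\rho<1$. If $H$ is regular and $F_H(x)\ge N\Par$, let $x^0=x$ and $x^{j+1}=x^j+\tau\nabla F_H(x^j)$. Otherwise let $x^j=0$ for all $j$. In the first case, take $\tau$ to be a small constant. By induction, using \eqref{eq:inside} and the bounds on $\nabla F_H$, all iterates lie in $B_N'$ and
\[
F_H(x^{j+1})\ge F_H(x^j)+\tfrac\tau2N\|\nabla F_H(x^j)\|_N^2 .
\]
Since $F_H\le CN$, there is a constant $J$ such that $x^j\in\Crit_{\alpha/2}(H)$ for some $j\le J$.

Define $x'^j$ in the same way from $(H',x')$. Suppose that $(H,H')$ is regular and $\mathcal E'$ holds. If $\eta$ and $1-\rho_1$ are small, then $x'\in B_N'$, and $x'$ is high for $H'$ by \eqref{eq:pair}. Induction gives
\[
\|x^j-x'^j\|_N\le C^J(\eta+\sqrt{1-\rho}),\qquad j\le J .
\]
After decreasing $\eta$ and $1-\rho_1$ further, the event $\mathcal E$ of Proposition~\ref{prop:chain} therefore holds for $(H,x^j,H',x'^j)$ for some $j\le J$. For each fixed $j$, this tuple is a $\rho$-coupling of a $B_N'$-valued algorithm. Sum \eqref{eq:weighted} over $j$.
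\end{proof}

\subsection{Completion of the Proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\rho\ge\rho_1$, apply Proposition~\ref{prop:tap} to $x=\kappa\sigma$ with $w=1$, and use \eqref{eq:dominate}.

For $\rho<\rho_1$ we prove the bound with $\eta/2$ in place of $\eta$. Take independent $G^0,G^1,G^2$, independent of $(H',\sigma')$, and set
\[
\tH^i=\rho\tH'+\sqrt{\rho_1-\rho^2}\,G^0+\sqrt{1-\rho_1}\,G^i,\qquad i=1,2 .
\]
Given all of these, draw $\sigma^1,\sigma^2$ independently, with $\sigma^i$ drawn from the conditional law of $\sigma$ given $(H,H',\sigma')$, evaluated at $(H^i,H',\sigma')$. Each tuple $(H^i,\sigma^i,H',\sigma')$ is a copy of the original coupling, and $(H^1,\sigma^1,H^2,\sigma^2)$ is a $\rho_1$-coupling.

Let $\mathsf p$ be the probability to be bounded. The two copies are conditionally i.i.d. given $(H',\sigma',G^0)$, so the event occurs in both with probability at least $\mathsf p^2$. In that case $\sigma^1$ succeeds and $\|\sigma^1-\sigma^2\|_N\le\eta$. The first case now gives $\mathsf p^2\le Ce^{-c(1-\rho_1)N}$.
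\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $\sigma=\pi(f(H))$ and $\sigma'=\pi(f(H'))$. Take $\rho=1-k/N$, where the constant $k$ is large enough that the factor $Ce^{-c(1-\rho)N}$ in Proposition~\ref{prop:tap} is at most $1/2$. Define
\[
w(H)=\min\Big\{1,\frac{(H(\sigma)/N-\ALG-5\eps)_+}{3\eps}\Big\},
\]
and abbreviate $w=w(H)$, $w'=w(H')$. For a regular pair, $|w-w'|\le C(\|\sigma-\sigma'\|_N+\sqrt{1-\rho})$. So by \eqref{eq:hermite}, both $\E(w-w')^2$ and $\P[\|\sigma-\sigma'\|_N>\eta]$ are at most $C(1+I(f))/N$.

If $H$ is regular and $w>0$, then $F_H(\kappa\sigma)\ge N(\Par+2\eps)$ by \eqref{eq:dominate}. Proposition~\ref{prop:tap} therefore gives
\[
\E w^2=\E ww'+\tfrac12\E(w-w')^2\le\tfrac12\E w^2+C(1+I(f))/N .
\]
Since $w=1$ whenever $H(\sigma)/N\ge\ALG+8\eps$, the theorem follows.
\end{proof}

\subsection{Overlap Concentrated Algorithms}

An overlap concentrated algorithm need not be stable. We average it over a tree of correlated Hamiltonians, built as in \cite{HS25a}. The average is stable, and by Proposition~\ref{prop:concave} averaging barely decreases $F_H$.

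\begin{proof}[Proof of Theorem~\ref{thm:oc}]
Let $\mathsf p$ be the probability that $\cA$ reaches $\ALG+8\eps$, and let $\Gamma(\rho)=\sum_j\rho^j\mathsf W_j(\cA)$ be the expected overlap at correlation $\rho$. The function $\Gamma:[0,1]\to[0,1]$ is continuous, nondecreasing and convex, so $\Gamma'(\rho)\le1/(1-\rho)$.

Choose a constant $p_0<1$ such that $\sup_{B_N}|H-H'|\le\eps N$ for regular $\sqrt{p_0}$-correlated pairs. Choose a constant $\rho\in[\rho_1,1)$ with $(1-\rho)/(1-p_0)\le\eta^2/4$. Let $d=\lceil4/r^2\rceil$, and choose $p_0\le p_1\le\dots\le p_d=1$ with $\Gamma(p_j)-\Gamma(p_{j-1})\le r^2/4$. Let $k$ be a large constant and set $\iota=1/k$.

Given $H$, attach independent copies $G^v$ to the non-root vertices $v$ of the $k$-ary tree of depth $d$. For a leaf $u\in[k]^d$, let
\[
\tH^u=\sqrt{p_0}\,\tH+\sum_{j=1}^d\sqrt{p_j-p_{j-1}}\,G^{(u_1,\dots,u_j)} .
\]
Two leaves whose last common ancestor has depth $j$ are $p_j$-correlated. For a vertex $v$, let $x^v$ be the average of $\kappa\cA(H^u)$ over the leaves $u$ below $v$. The root value $x$ is a randomized algorithm applied to $H$. Running it with independent trees on $\rho$-correlated $H,H'$ gives a $\rho$-coupling $(H,x,H',x')$, in which leaves of different trees are $p_0\rho$-correlated.

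Applying Jensen's inequality at each level shows that $\cA$ succeeds at all leaves of the first tree with probability at least $\mathsf p^{k^d}$. Outside an event of probability $4k^{2d}\nu+Ce^{-cN}$, all overlaps between leaf outputs of the two trees are within $1/k$ of their means, $H$ is good, and every pair $(H,H^u)$ is regular. Assume all of these events hold. Expanding the square gives
\[
\|x-x'\|_N^2\le2\big(\Gamma(p_0)-\Gamma(p_0\rho)\big)+6/k\le\eta^2 .
\]
By \eqref{eq:dominate} and the choice of $p_0$, every leaf satisfies $F_H(x^u)\ge N(\Par+4\eps)$. By \eqref{eq:inside} and convexity, all $x^v$ lie in $B_N'$.

Let $v$ have depth $j-1$ and children $v1,\dots,vk$. The matrix $(\la x^{vi},x^{vi'}\ra_N)_{i,i'}$ is entrywise within $1/k$ of $\kappa^2\Gamma(p_{j-1})\mathbf 1\mathbf 1^\top+bI$, for some $0\le b\le\min(1,r^2/4+1/k)$. The vectors $e_i=x^{vi}-x^v$ thus satisfy $\|e_i\|_N^2\le b+4/k\le r^2$, and their Gram matrix has operator norm at most $2$. With $\Pi$ the projection of Proposition~\ref{prop:concave} at $z=x^v$, it follows that $\sum_i\|\Pi e_i\|_N^2\le2K$. Integrating that proposition along a segment gives
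\[
F_H(x^{vi})/N\le F_H(x^v)/N+\la\nabla F_H(x^v),e_i\ra_N+\tfrac K2\|\Pi e_i\|_N^2 .
\]
Since $\sum_ie_i=0$, the value $F_H(x^v)/N$ is at least the average over the children minus $K^2/k$. Hence $F_H(x)/N\ge\Par+4\eps-dK^2/k\ge\Par+2\eps$ for large $k$.

Proposition~\ref{prop:tap} with $w=1$ now yields $\mathsf p^{k^d}\le4k^{2d}\nu+Ce^{-cN}$. Take $k^d$-th roots, using $(4y^2)^{1/y}\le3$ for $y\ge4$.
\end{proof}

\section{Concavity of the TAP Functional up to Bounded Rank}\label{sec:concave}

In this section we prove Proposition~\ref{prop:concave}. We first study the Hessian of $H$ at a fixed point, and then show that at every point it differs from a typical one by a matrix of bounded Frobenius norm.

\subsection{The Hessian at a Fixed Point}

Fix $x\in B_N'$. In this subsection write $\theta=\xi''(q(x))$, $a=a(x)$ and $\ell=\ell(x)$, and recall that $\ell\ge\theta\bar a+2\lambda$. Let $Q=\diag(1/a_i+\ell)$ and $r_0=\lambda/(4\xi''(1))$.

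\begin{definition}\label{def:typical}
A symmetric matrix $W$ is \emph{$(x,\delta)$-typical} if it satisfies the following.
\begin{enumerate}
\item[(i)] $\|W\|_{\rm op}\le3\sqrt{\xi''(1)}$, and $W\preceq\diag(1/a_i'+\ell-\lambda)$ for all $a'\in[a_-,a_+]^N$ with $\|a'-a\|_N\le r_0$.
\item[(ii)] With $R=(Q-W)^{-1}$, $\chi=N^{-1}\Tr R$ and $\omega=\ell-\theta\chi$,
\[
\omega\ge0,\qquad\max_i\big|R_{ii}-(1/a_i+\omega)^{-1}\big|\le\delta,\qquad\frac\theta N\sum_iR_{ii}^2\le1+\delta .
\]
\end{enumerate}
\end{definition}

Condition (i) with $a'=a$ implies $cI\preceq R\preceq\lambda^{-1}I$. Let $W_0$ be a GOE matrix, normalized by $\E\la u,W_0u\ra\la u',W_0u'\ra=2\la u,u'\ra^2/N$.

\begin{lemma}\label{lem:goe}
For each $\delta>0$, the matrix $W=\sqrt\theta\,W_0$ is $(x,\delta)$-typical with probability $1-o(1)$, uniformly in $x$.
\end{lemma}

\begin{proof}
The operator norm bound is standard. For Euclidean unit vectors with $\la u,u'\ra=t$, the increment of $\la u,W_0u\ra$ has variance $4(1-t^2)/N\le8(1-t)/N$. The right side is the increment variance of $2\la z,u\ra/\sqrt N$, where $z$ is a standard Gaussian vector. The Sudakov--Fernique inequality, which holds for processes with a common mean function, gives
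\begin{align*}
\E\sup_{u,a'}\Big\{\la u,Wu\ra-\sum_i\frac{u_i^2}{a_i'}\Big\}
&\le\E\sup_{u,a'}\Big\{2\sqrt{\theta/N}\,\la z,u\ra-\sum_i\frac{u_i^2}{a_i'}\Big\}\\
&\le\E\sup_{a'}\frac\theta N\sum_ia_i'z_i^2\ \le\ \theta\bar a+\sqrt3\,\theta r_0\ \le\ \ell-\frac{3\lambda}2 .
\end{align*}
Gaussian concentration now proves (i).

For (ii), let $R^{(i)}$ be the inverse of $Q-W$ with row and column $i$ deleted. Let $w_i$ be column $i$ of $W$ with its diagonal entry deleted. Block inversion gives
\[
1/R_{ii}=1/a_i+\ell-W_{ii}-\la w_i,R^{(i)}w_i\ra,\qquad
(R^2)_{ii}=R_{ii}^2\big(1+\|R^{(i)}w_i\|_2^2\big).
\]
Under (i), $R^{(i)}$ has norm at most $1/\lambda$ and, when padded with zeros, differs from $R$ by a matrix of rank one. So the traces of $R^{(i)}$ and $(R^{(i)})^2$ are within $O(1)$ of those of $R$ and $R^2$. The vector $w_i\sim\mathcal N(0,\theta I/N)$ is independent of $R^{(i)}$. Put $\chi_2=N^{-1}\Tr R^2$. By concentration of Gaussian quadratic forms and a union bound, with probability $1-o(1)$ we have, uniformly in $i$,
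\begin{equation}\label{eq:pastur}
1/R_{ii}=1/a_i+\omega+o(1),\qquad(R^2)_{ii}=R_{ii}^2(1+\theta\chi_2)+o(1).
\end{equation}
Averaging the second relation gives $\frac\theta N\sum_iR_{ii}^2=\theta\chi_2/(1+\theta\chi_2)+o(1)\le1+o(1)$.

It remains to show that $\omega\ge0$. The first relation in \eqref{eq:pastur} gives $a_i-R_{ii}=\omega a_iR_{ii}+o(1)$. Hence
\[
\omega\ge2\lambda+\theta(\bar a-\chi)=2\lambda+\omega\cdot\frac\theta N\sum_ia_iR_{ii}+o(1).
\]
If $\omega<0$, then $a_i\le R_{ii}+o(1)$, so $\frac\theta N\sum_ia_iR_{ii}\le1+o(1)$. The display then gives $0\ge2\lambda-o(1)$, which is impossible.
\end{proof}

\subsection{Uniform Control of the Hessian}

\begin{lemma}\label{lem:uniform}
For each $\delta\in(0,1)$ there is $K_\delta$ such that the following holds w.o.p., with constants depending on $\delta$. For every $m\in B_N'$ there are $x\in B_N'$ with $\|x-m\|_N\le\delta$ and a decomposition $\nabla^2H(x)=W+E$, where $W$ is $(x,\delta)$-typical and $\|E\|_F\le K_\delta$.
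\end{lemma}

\begin{proof}
Fix $x$ and let $q=q(x)$. Differentiating the covariance of $\tH$ shows that
\begin{equation}\label{eq:hesslaw}
\nabla^2H(x)\overset d=\sqrt{\xi''(q)}\,W_0+\frac{\sqrt{\xi'''(q)}}N(xz^\top+zx^\top)+\frac{\sqrt{\xi''''(q)}}{N^{3/2}}\,z_0\,xx^\top,
\end{equation}
where $(z_0,z)$ is a standard Gaussian vector independent of $W_0$. Consider the Frobenius distance from the right side to the set of $(x,\delta)$-typical matrices. It is a $CN^{-1/2}$-Lipschitz function of the underlying standard Gaussians. By Lemma~\ref{lem:goe}, its median is at most $C$ for large $N$. So it exceeds $C+t$ with probability at most $e^{-ct^2N}$. Take $t$ large in terms of $\delta$, and apply a union bound over a $\delta$-net of $B_N'$ of size at most $(3/\delta)^N$.
\end{proof}

Next we linearize every part of $\nabla F_H$ except its coordinatewise part. Write $\dot a(x)=\partial_yA(q(x),x)$.

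\begin{lemma}\label{lem:linear}
Let $H$ be regular, and let $x,m,m'\in B_N'$ satisfy $\|m-x\|_N,\|m'-x\|_N\le t$. With $v=m'-m$ and $q=q(m)$,
\[
\nabla F_H(m')-\nabla F_H(m)=\nabla^2H(x)v-\big[X(q,m')-X(q,m)\big]-\ell(x)v+O(\Upsilon),
\]
where $\Upsilon=t\|v\|_N+|\la x,v\ra_N|+|\la\dot a(x),v\ra_N|$.
\end{lemma}

\begin{proof}
Let $q'=q(m')$. Then $q'-q=\la m+m',v\ra_N=O(\Upsilon)$. By Lemma~\ref{lem:smooth}, replacing $q'$ by $q$ in $X(q',m')$ or $A(q',m')$ costs $O(\Upsilon)$. By the mean value theorem,
\[
\overline{A(q,m')}-\overline{A(q,m)}=\la\partial_yA(q,y),v\ra_N
\]
for some $y$ with each $y_i$ between $m_i$ and $m_i'$. Since $\|y-x\|_N\le2t$, we have $\partial_yA(q,y)=\dot a(x)+O(t)$. Hence $\ell(m')-\ell(m)=O(\Upsilon)$. Finally, $\ell(m)=\ell(x)+O(t)$, and regularity gives $\nabla H(m')-\nabla H(m)=\nabla^2H(x)v+O(t\|v\|_N)$. Substitute these estimates into \eqref{eq:grad}.
\end{proof}

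\begin{proof}[Proof of Proposition~\ref{prop:concave}]
Let $r$ be a small constant. Assume that $H$ is regular and satisfies Lemma~\ref{lem:uniform} with $\delta=r$. Given $z$, take the corresponding $x,W,E$. Let $\Pi$ project onto the span of $x$, $\dot a(x)$, and the eigenvectors of $E$ with eigenvalue above $\lambda/8$. Its rank is at most $2+64K_r^2/\lambda^2$.

Let $m,m'$ be within $r$ of $z$, and apply Lemma~\ref{lem:linear} with $t=2r$. By the mean value theorem, $X(q,m_i')-X(q,m_i)=v_i/a_i'$, where $a_i'=A(q,y_i)$ for some $y_i$ between $m_i$ and $m_i'$. For small $r$ we have $\|a'-a(x)\|_N\le Cr\le r_0$. Definition~\ref{def:typical}(i) then gives
\[
\la\nabla F_H(m')-\nabla F_H(m),v\ra_N\le-\lambda\|v\|_N^2+\la v,Ev\ra_N+Cr\|v\|_N^2+C\|\Pi v\|_N\|v\|_N,
\]
with $C$ independent of $r$. Choose $r$ so that $Cr\le\lambda/8$. To finish, use
\[
\la v,Ev\ra_N\le\tfrac\lambda8\|v\|_N^2+K_r\|\Pi v\|_N^2,\qquad
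C\|\Pi v\|_N\|v\|_N\le\tfrac\lambda4\|v\|_N^2+\tfrac{C^2}\lambda\|\Pi v\|_N^2 .\qedhere
\]
\end{proof}

\section{Linear Response of High Critical Points}\label{sec:response}

In this section we prove Proposition~\ref{prop:response}. We show that a high point must violate one of two identities, and then that $\Delta$ detects the violation.

\subsection{Gaussian Local Fields and the Parisi Functional}

Let $(Y_t)_{t\in[0,1]}$ be a centered continuous Gaussian martingale with $\E Y_t^2=\xi'(t)$.

\begin{lemma}\label{lem:ito}
Let $q\in[0,1)$, and let $M:\R\to\R$ be $C^1$ with bounded derivative. Suppose that $\E M(Y_q)^2=q$ and $\xi''(q)\,\E M'(Y_q)^2\le1$. Then
\[
\E\big[M(Y_q)(h+Y_q)+\Lambda(q,M(Y_q))\big]-\frac12\int_q^1t\xi''\zeta\,dt\le\Par .
\]
\end{lemma}

\begin{proof}
For $t\le q$ let $u_t=\E[M(Y_q)\mid Y_t]$, which is a martingale. By the Gaussian Poincar\'e inequality and the monotonicity of $\xi''$,
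\[
q-\E u_t^2\le(\xi'(q)-\xi'(t))\,\E M'(Y_q)^2\le q-t .
\]
Thus $\E u_t^2\ge t$. Let $\Xi_t=h+Y_t+\int_0^t\xi''(t')\zeta(t')u_{t'}\,dt'$. By It\^o's formula and \eqref{eq:pde}, the drift of $\Phi(t,\Xi_t)$ is
\[
\xi''\zeta\big(u_t\,\partial_x\Phi-\tfrac12(\partial_x\Phi)^2\big)\le\tfrac12\xi''\zeta u_t^2 .
\]
The local martingale part is a true martingale, because $\partial_x\Phi$ grows linearly. So $\E\Phi(q,\Xi_q)\le\Phi(0,h)+\frac12\int_0^q\xi''\zeta\,\E u_t^2\,dt$. Now use $\Lambda(q,u_q)\le\Phi(q,\Xi_q)-u_q\Xi_q$ and $\E u_qu_t=\E u_t^2$ to get
\[
\E[u_q(h+Y_q)+\Lambda(q,u_q)]\le\Phi(0,h)-\frac12\int_0^q\xi''\zeta\,\E u_t^2\,dt\le\Phi(0,h)-\frac12\int_0^qt\xi''\zeta\,dt .\qedhere
\]
\end{proof}

Let $\ell_+$ be a constant upper bound for $\ell$ on $B_N'$.

\begin{lemma}\label{lem:stein}
There is $\delta_0\in(0,\eps/2)$ such that the following holds for all $N$. Let $m\in B_N'$, $q=q(m)$ and $\omega\in[0,\ell_+]$. Define
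\[
y_i=X(q,m_i)+\omega m_i-h,\qquad b_i=(1/a_i(m)+\omega)^{-1}.
\]
Suppose that $\xi''(q)\|b\|_N^2\le1+\delta_0$ and
\begin{equation}\label{eq:stein}
\big|\la\phi(m),y\ra_N-\xi'(q)\la\phi'(m),b\ra_N\big|\le\delta_0\qquad\text{for all }\phi\in\mathcal T .
\end{equation}
Then $\xi'(q)\bar b+h\bar m+U(m)\le\Par+\eps/2$.
\end{lemma}

\begin{proof}
Suppose not, and take a sequence of counterexamples, indexed by $n$, with $\delta_0\to0$. Pass to a subsequence along which $q_n\to q$ and $\omega_n\to\omega$. The maps $J_n(t)=X(q_n,t)+\omega_nt-h$ satisfy $J_n(0)=-h$, $c\le J_n'\le C$ and $|J_n''|\le C$. Their inverses $M_n$ are uniformly Lipschitz and converge, locally uniformly along with their derivatives, to a $C^1$ function $M$. In the $n$-th example, $m_i=M_n(y_i)$ and $b_i=M_n'(y_i)$.

Let $\nu_n$ be the empirical law of $y$. If $g\in C_c^\infty(\R)$ or $g$ is the identity, then a fixed positive multiple of $g\circ J_n$ lies in $\mathcal T$ for all $n$. Since $J_n'(m_i)b_i=1$, the hypothesis \eqref{eq:stein} gives
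\[
\int\big(yg(y)-\xi'(q_n)g'(y)\big)\,\nu_n(dy)\to0 .
\]
Taking $g$ to be the identity shows that the second moment of $\nu_n$ tends to $\xi'(q)$. Taking $g\in C_c^\infty$ shows that every weak limit point satisfies Stein's characterization of $\mathcal N(0,\xi'(q))$. This includes the case $\xi'(q)=0$, where it forces a point mass at $0$. So $\nu_n$ converges to the law of $Y_q$ in the $2$-Wasserstein metric.

We may therefore pass to the limit in averages of continuous functions of quadratic growth. This gives $\E M(Y_q)^2=q$ and $\xi''(q)\E M'(Y_q)^2\le1$. It also gives
\[
\xi'(q_n)\bar b\to\xi'(q)\E M'(Y_q)=\E[Y_qM(Y_q)].
\]
Hence $\xi'(q_n)\bar b+h\bar m+U(m)$ converges to the left side of the inequality in Lemma~\ref{lem:ito}. That lemma gives a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:response}}

Take $\delta_0$ from Lemma~\ref{lem:stein}. In this proof the constants in $O(\cdot)$ do not depend on $s_0$, and $N$ is large in terms of $s_0$. We may assume that $H$ is regular and satisfies Lemma~\ref{lem:uniform} with $\delta=s_0\le2s$. Condition on $(H,m)$ and suppose that $m\in\Crit_{s^2}(H)$ is high. From now on only $G$ is random.

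\paragraph{Step 1: One of two identities fails.}
Let $x,W,E$ be given by Lemma~\ref{lem:uniform} at $m$, and let $Q,R,\chi,\omega$ be as in Definition~\ref{def:typical}. Put $q=q(m)$, and define $y,b$ as in Lemma~\ref{lem:stein} using this $\omega$. Since $\|x-m\|_N\le2s$, typicality and \eqref{eq:grad} give
\begin{equation}\label{eq:identify}
b=(R_{ii})_{i\le N}+O(s),\qquad\bar b=\chi+O(s),\qquad y=\nabla\tH(m)-\xi''(q)\chi\,m+O(s).
\end{equation}
In particular $\xi''(q)\|b\|_N^2\le1+O(s)\le1+\delta_0$ for small $s_0$. As $m$ is high, $\tH(m)/N+h\bar m+U(m)\ge\Par+\eps$. By Lemma~\ref{lem:stein}, there is $\phi\in\mathcal T$ such that at least one of
\begin{equation}\label{eq:fails}
\tH(m)/N-\xi'(q)\bar b,\qquad\la\phi(m),y\ra_N-\xi'(q)\la\phi'(m),b\ra_N
\end{equation}
has absolute value at least $\delta_0$. Fix this $\phi$, which does not depend on $G$.

\paragraph{Step 2: Gaussian estimates.}
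Define
\[
g=\nabla G(m),\qquad\hat g=\nabla^2G(m)\phi(m),\qquad v=Rg,\qquad m^\circ=m+sv .
\]
Differentiating the covariance of $G$, and writing $\beta=\la m,\phi(m)\ra_N$, we find
\[
\E gg^\top=\xi'(q)I+\frac{\xi''(q)}Nmm^\top,\qquad
\E g\hat g^\top=\xi''(q)\beta I+\frac{\xi''(q)\phi(m)m^\top+\xi'''(q)\beta\,mm^\top}N .
\]
By these formulas and \eqref{eq:hesslaw}, the centered Gaussian vectors $g,\hat g,v$ have covariance matrices of norm $O(1)$. In particular $\E v_i^4=O(1)$. We claim that w.o.p., $G$ is regular, $G(m)/N=O(s^2)$, $v=O(1)$, and
\begin{gather}
\|Ev\|_N+|\la x,v\ra_N|+|\la\dot a(x),v\ra_N|=O(s),\label{eq:g1}\\
X(q,m^\circ)-X(q,m)=s\,\diag(1/a_i(x))\,v+O(s^2),\label{eq:g2}\\
\la g,v\ra_N=\xi'(q)\chi+O(s),\qquad\la\hat g,v\ra_N=\xi''(q)\chi\beta+O(s),\label{eq:g3}\\
\la\phi(m^\circ),g\ra_N=s\,\xi'(q)\la\phi'(m),b\ra_N+O(s^2).\label{eq:g4}
\end{gather}

Each vector in these displays is a Lipschitz function of a standard Gaussian vector in the Euclidean norms. Its Lipschitz constant and its mean squared $\|\cdot\|_N$ norm are bounded independently of $N$. By Gaussian concentration, w.o.p. the $\|\cdot\|_N$ norm of such a vector is within $s^2$ of its root mean square. By polarization, w.o.p. the inner product of two such vectors is within $s^2$ of its mean. So it suffices to check the estimates on average.

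For \eqref{eq:g1}, the mean squares are $O((1+K_{s_0}^2)/N)$. For \eqref{eq:g2}, Lemma~\ref{lem:smooth} bounds coordinate $i$ of the error by
\[
Cs|v_i|\big(|a_i(m)-a_i(x)|+s|v_i|\big),
\]
so the error has mean squared norm $O(s^4)$. For \eqref{eq:g3}, use the two covariance formulas, whose rank one terms contribute $O(1/N)$. For \eqref{eq:g4}, Taylor expansion of $\phi$ gives
\[
\E\la\phi(m^\circ),g\ra_N=\frac sN\sum_i\phi'(m_i)\,\E[v_ig_i]+O(s^2)=\frac{s\,\xi'(q)}N\sum_i\phi'(m_i)R_{ii}+O(s^2),
\]
and we apply \eqref{eq:identify}. This proves the claim, and we work on this event from now on.

\paragraph{Step 3: The point $m^\circ$ is nearly critical.}
We have $\|m^\circ-m\|_N=O(s)$, so $m^\circ\in B_N'$ by \eqref{eq:inside}. Lemma~\ref{lem:linear} with $t=O(s)$, together with \eqref{eq:g1} and \eqref{eq:g2}, gives
\[
\nabla F_H(m^\circ)=\nabla F_H(m)+s(W-Q)v+O(s^2)=-sg+O(s^2).
\]
Regularity of $H$ and $G$ gives $\nabla F_{H^\circ}(m^\circ)=\nabla F_H(m^\circ)+sg+O(s^2)$. Hence $m^\circ\in\Crit_{C_0s^2}(H^\circ)$ for a constant $C_0$ independent of $s_0$.

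\paragraph{Step 4: The statistic $\Delta$ detects the failure.}
Expand $G^\circ=s\tH-\sqrt{1-s^2}\,G$ around $m$. By regularity, \eqref{eq:g3} and \eqref{eq:identify},
\begin{align*}
G^\circ(m^\circ)/N&=s\tH(m)/N-G(m)/N-s\la g,v\ra_N+O(s^2)\\
&=s\big(\tH(m)/N-\xi'(q)\bar b\big)+O(s^2).
\end{align*}
Similarly $\nabla G(m^\circ)=g+s\nabla^2G(m)v+O(s^2)$ and $\phi(m^\circ)=\phi(m)+O(s)$. Using \eqref{eq:g4} as well,
\begin{align*}
\la\phi(m^\circ),\nabla G^\circ(m^\circ)\ra_N
&=s\la\phi(m),\nabla\tH(m)\ra_N-\la\phi(m^\circ),g\ra_N-s\la\hat g,v\ra_N+O(s^2)\\
&=s\big(\la\phi(m),y\ra_N-\xi'(q)\la\phi'(m),b\ra_N\big)+O(s^2).
\end{align*}
The coefficients of $s$ are the two quantities in \eqref{eq:fails}. Therefore $\Delta(G^\circ,m^\circ)\ge\delta_0s-O(s^2)\ge\delta_0s/2$ for small $s_0$. \qed

\section{Attaining the Threshold Without a Minimizer}\label{sec:alg}

We first obtain a martingale from the Parisi functional by duality, and then simulate it by AMP.

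\subsection{A Nearly Feasible Martingale}

Let $Y$ be as in Section~\ref{sec:response}, and let $\Omega$ be an independent uniform variable on $[0,1]$. Let $\mathcal U$ be the set of $[-1,1]$-valued martingales $(u_t)_{t\in[0,1]}$ for the filtration generated by $\Omega$ and $Y$. For $u\in\mathcal U$ define
\[
\mathsf E(u)=\E[u_1(h+Y_1)],\qquad\varphi_u(t)=\E u_t^2 .
\]
The function $\varphi_u$ is nondecreasing. The set of pairs $(\mathsf E(u),\varphi_u)$ is convex, because $\Omega$ can be used to choose at random between two martingales.

\begin{lemma}\label{lem:dual}
For each $\delta\in(0,1)$ there is $u\in\mathcal U$ with $\mathsf E(u)\ge\ALG^\Is-\delta$ and $\varphi_u(t)\ge t-\delta^2$ for all $t$.
\end{lemma}

\begin{proof}
For $\zeta\in\mathscr S$, the Auffinger--Chen representation (\cite{AC15}; see \cite[Proposition 6.7]{HS25a} for non-monotone $\zeta$) states that
\[
\Phi_\zeta(0,h)=\sup_v\E\Big[\Big|h+Y_1+\int_0^1\xi''\zeta v_t\,dt\Big|-\frac12\int_0^1\xi''\zeta v_t^2\,dt\Big],
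\]
where $v$ ranges over bounded adapted processes. Given $v$, let $u_1$ be the sign of the quantity inside the absolute value, and let $u$ be its Doob martingale. Since $\E[u_1v_t-\frac12v_t^2]=\E[u_tv_t-\frac12v_t^2]\le\frac12\varphi_u(t)$, we obtain
\begin{equation}\label{eq:lagrange}
\ALG^\Is\le\Par^\Is(\zeta)\le\sup_{u\in\mathcal U}\Big\{\mathsf E(u)+\frac12\int_0^1\xi''(t)\zeta(t)(\varphi_u(t)-t)\,dt\Big\}.
\end{equation}

Take $n\ge3/\delta^2$. Let $I_j=[\frac{j-1}n,\frac jn)$ and $g_j(u)=\frac12\int_{I_j}\xi''(t)(\varphi_u(t)-t)\,dt$. Apply \eqref{eq:lagrange} to all $\zeta=\sum_jz_j1_{I_j}$ with $z\in[0,L]^n$. The vectors $(\mathsf E(u),g_1(u),\dots,g_n(u))$ form a bounded convex set. By the finite-dimensional minimax theorem, some $u$ satisfies
\[
\mathsf E(u)-L\sum_j\max(-g_j(u),0)\ge\ALG^\Is-\delta .
\]
As $\mathsf E$ is bounded and $\int_{I_j}\xi''>0$, taking $L$ large forces $g_j(u)\ge-\frac1{2n}\int_{I_j}\xi''$ for every $j$. So each $I_j$ contains a point with $\varphi_u(t)\ge t-1/n$. By monotonicity, $\varphi_u(t)\ge t-3/n$ for all $t$.
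\end{proof}

\subsection{The Energy of an AMP Iterate}

Let $Z^0$ be a bounded random variable, and let $f_j:\R^{j+1}\to[-1,1]$ be measurable. Recursively define $M^j=f_j(Z^0,\dots,Z^j)$ and a centered Gaussian sequence $(Z^j)_{j\ge1}$, independent of $Z^0$, by
\begin{equation}\label{eq:se}
\E Z^{i+1}Z^{j+1}=\xi'(\E M^iM^j),\qquad i,j\ge0 .
\end{equation}
Suppose that the $f_j$ are smooth with bounded first and second derivatives. Let $z^0\in\R^N$ have i.i.d. entries distributed as $Z^0$, independent of $H$. The associated AMP iteration is
\begin{equation}\label{eq:amp}
m^j=f_j(z^0,\dots,z^j),\qquad
z^{j+1}=\nabla\tH(m^j)-\sum_{i=1}^j\xi''(\E M^jM^{i-1})\,\E[\partial_if_j]\,m^{i-1},
\end{equation}
where $\partial_if_j$ is the derivative in $Z^i$, evaluated at $(Z^0,\dots,Z^j)$. State evolution \cite[Proposition 3.1]{AMS21} states that for each $j$, the empirical law of the coordinates of $(z^0,\dots,z^j)$ converges in probability, in the $2$-Wasserstein metric, to the law of $(Z^0,\dots,Z^j)$. (Replacing empirical averages in the coefficients of \eqref{eq:amp} by their limits changes the iterates by $o(1)$.)

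\begin{lemma}\label{lem:energy}
For any measurable $f_0,\dots,f_J$ as above and any $\delta>0$, there is an iteration \eqref{eq:amp} with smooth nonlinearities such that, with probability $1-o(1)$,
\[
H(m^J)/N\ge\E[M^J(h+Z^{J+1})]-\delta .
\]
\end{lemma}

\begin{proof}
First suppose that the $f_j$ are smooth, and put $c_i=\E M^JM^{i-1}$. For $t\in[0,1]$, apply state evolution with $tf_J$ in place of $f_J$. Gaussian integration by parts gives
\[
\la\nabla\tH(tm^J),m^J\ra_N\to\sum_{i=1}^J\E[\partial_if_J]\big(\xi'(tc_i)+tc_i\,\xi''(tc_i)\big)
\]
in probability. The left side is uniformly bounded when $H$ is regular, so we may integrate over $t\in[0,1]$. This yields
\[
\tH(m^J)/N\to\sum_{i=1}^J\E[\partial_if_J]\,\xi'(c_i)=\E[M^JZ^{J+1}].
\]
The external field contributes $h\,\E M^J$.

For measurable $f_j$, we show by induction on $j$ that the law of $(Z^0,\dots,Z^{j+1},M^0,\dots,M^j)$ is a weak limit of the corresponding laws for smooth nonlinearities. Assume this for $j-1$; for $j=0$ nothing is needed. Approximate $f_j$ in $L^2(\mathrm{Law}(Z^0,\dots,Z^j))$ by smooth, compactly supported, $[-1,1]$-valued functions. The continuous mapping theorem and a diagonal argument give convergence of the law of $(Z^0,\dots,Z^j,M^0,\dots,M^j)$. Then the covariances \eqref{eq:se} converge, and hence so does the law of $(Z^0,\dots,Z^{j+1})$. Every limit point of the full joint law satisfies $M^i=f_i(Z^0,\dots,Z^i)$ almost surely, and so equals the desired law. Finally, $\E[M^J(h+Z^{J+1})]$ converges by uniform integrability.
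\end{proof}

\subsection{Proof of Theorems~\ref{thm:alg} and \ref{thm:intro}(b)}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Take the martingale of Lemma~\ref{lem:dual} for a small $\delta$. Using $\Omega$, replace it by the constant $1$ with probability $\delta$. The resulting $u\in\mathcal U$ satisfies $\mathsf E(u)\ge\ALG^\Is-C\delta$ and
\[
\varphi_u(t)\ge\delta+(1-\delta)(t-\delta^2)\ge t+\delta^2\qquad\text{for }t\le1-2\delta .
\]
Let $t_0=0$ and $t_{j+1}=\varphi_u(t_j)$. This sequence is nondecreasing, and $t_J\ge1-2\delta$ for some $J\le\lceil\delta^{-2}\rceil$. Set
\[
M^j=u_{t_j}\quad(0\le j\le J),\qquad Z^j=Y_{t_j}\quad(1\le j\le J+1).
\]
Let $Z^0\in[0,1]$ be a Borel encoding of $\Omega$ together with the Gaussian bridges of $Y$ between consecutive times $t_0,\dots,t_J$. Then $Z^0$ is independent of $(Z^j)_{j\ge1}$, and $M^j$ is a measurable function of $(Z^0,\dots,Z^j)$. For $i\le j$ we have $\E M^iM^j=\varphi_u(t_i)=t_{i+1}$, so \eqref{eq:se} holds. By the martingale property,
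\[
\E[M^J(h+Z^{J+1})]=\E[u_1(h+Y_{t_J})]\ge\mathsf E(u)-\sqrt{\xi'(1)-\xi'(t_J)}\ge\ALG^\Is-C\sqrt\delta .
\]
Lemma~\ref{lem:energy} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}(b)]
We first find a deterministic $\cA:\sH_N\to\cD_N$ that reaches $\ALG-\eps/2$ with probability $1-o(1)$ and satisfies, for all $\rho$-correlated pairs,
\begin{equation}\label{eq:algstable}
\E\|\cA(H)-\cA(H')\|_N^2\le C(1-\rho)+Ce^{-cN}.
\end{equation}
In the Ising case, take the algorithm of Theorem~\ref{thm:alg} and fix a suitable value of $z^0$. For a regular pair, \eqref{eq:pair} and induction in \eqref{eq:amp} show that corresponding iterates differ by $O(\sqrt{1-\rho})$. This gives \eqref{eq:algstable}.

In the spherical case, $O_\eps(1)$-Lipschitz algorithms reaching $\ALG^\Sp-\eps/2$ are known for all mixtures \cite{AMS21,Sel24,HS24}. These works use the closed form of $\ALG^\Sp$ in \cite[Proposition 2.2]{HS25a}, whose derivation does not use evenness. A $\tau$-Lipschitz map into $\R^N$ has a Jacobian of rank at most $N$, so $I(\cA)\le\tau^2$. Then \eqref{eq:hermite} gives \eqref{eq:algstable}.

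Now take $\rho=1-1/D_N$ in \eqref{eq:hermite} and \eqref{eq:algstable}. This shows that $\sum_{j>D_N}\mathsf W_j(\cA)\to0$. So a finite part $f_N$ of the Hermite expansion of $\cA$, of degree at most $D_N$, satisfies $\E\|f_N\|_N^2\le1$ and $\E\|f_N-\cA\|_N^2\to0$. Since $\pi$ is $1$-Lipschitz and fixes $\cD_N$, regularity of $H$ implies that $\pi\circ f_N$ reaches $\ALG-\eps$ with probability $1-o(1)$.
\end{proof}

\appendix
\section{Bounds on the Parisi PDE}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
We claim that $\Phi(t,x)=x^2/(2B_\zeta(t))+\Psi(t,x)$, where $\Psi(t,\cdot)$ is even and convex, and each of its derivatives of order at least one is bounded uniformly in $t$. This holds at $t=1$. Suppose that it holds at $t'$ and that $\zeta=z>0$ on $[t,t')$. Put $v=\xi'(t')-\xi'(t)$ and $b=B_\zeta(t')/B_\zeta(t)$. Completing the square in \eqref{eq:colehopf} gives
\[
\Psi(t,x)=\frac{\log b}{2z}+\frac1z\log\E\exp\big(z\,\Psi(t',bx+\sqrt{bv}\,Z)\big).
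\]
This function is even, and it is convex by H\"older's inequality. Its derivatives are polynomials in tilted expectations of products of derivatives of $\Psi(t',\cdot)$, so they are bounded. If $z=0$, then $\Psi(t,x)=v/(2B_\zeta(t))+\E\Psi(t',x+\sqrt vZ)$, and the same conclusions hold. The claim follows by induction over the steps of $\zeta$.

Consequently $1/B\le\partial_{xx}\Phi\le C$, $|\partial_x\Phi|\le C|x|$, and all higher $x$-derivatives of $\Phi$ are bounded. Differentiating \eqref{eq:pde} shows that $|\partial_t\partial_x^k\Phi|\le C_k(1+|x|)$ for $k\ge1$, away from the jumps of $\zeta$. Since $X(t,\cdot)$ is the inverse of $\partial_x\Phi(t,\cdot)$, we have
\[
|X|\le B|y|,\qquad\partial_yX=1/A,\qquad\partial_tX=-(\partial_t\partial_x\Phi)(t,X)/A .
\]
The bounds on $A$ and its derivatives follow by the chain rule. The envelope theorem gives $\partial_y\Lambda=-X$ and $\partial_t\Lambda=(\partial_t\Phi)(t,X)$. By \eqref{eq:pde}, the latter equals $-\frac12\xi''(A+\zeta y^2)$.
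\end{proof}

\end{document}
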